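\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newenvironment{rmk}{\par\noindent\textbf{Remark.}}{\par}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\G}{\mathbb G}
\newcommand{\Gh}{\widehat{\mathbb G}}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\ra}{\longrightarrow}
\newcommand{\tw}[1]{\Sph\langle #1\rangle}
\newcommand{\dd}[1]{\partial^{[#1]}}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sw}{Sw}
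\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\holim}{holim}

\title{The Segal conjecture with twisted coefficients and the coassembly map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the homotopy fixed points of any action of a finite group on a finite $p$-complete spectrum are bounded below and of finite type. For a $p$-group they are assembled from finite geometric fixed point spectra. This extends the finiteness in the Segal conjecture from finite $G$-complexes to all homotopy coherent actions. The proof turns Steenrod operations into differential operators. We then classify the actions of $C_p$ on finite spectra modulo free cells, compute their $K$-theory, and show that the coassembly map for $A$-theory is not a completion for any nontrivial finite group.
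\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

If a finite group $G$ acts on a spectrum $V$, then $V^{hG}$ is the cohomology of $BG$ with coefficients twisted by $V$. In \cite{tower}, Malkiewich develops a calculus in which twisted cohomology theories are the building blocks of contravariant functors. For the gauge group of a bundle over a manifold, it gives a tower that begins with the string topology spectrum of Cohen and Jones \cite{CJ}. For a general functor $F$, the tower begins with the coassembly map $F\to P_1F$. The estimates in \cite{tower} depend on the dimension of the base, so they give no information when the base is $BG$. There we would like to know how large the layers are, and whether the tower converges.

The model for an answer is the Segal conjecture. If $G$ is a $p$-group and $X$ is a finite $G$-CW complex, Carlsson's theorem \cite{Car} gives, after $p$-completion,
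\begin{equation}\label{segal}
(\Sigma^\infty_+X)^{hG}\simeq\bigvee_{(H)}\Sigma^\infty_+(X^H)_{hW_GH}.
\end{equation}
Here $H$ runs over conjugacy classes of subgroups and $W_GH$ is the Weyl group. In particular the left side is bounded below, although $BG$ has cohomology in infinitely many degrees.

Formula (\ref{segal}) needs fixed sets. A parametrized spectrum over $BG$ does not have any, and it need not come from a finite $G$-complex. For example, a stable spherical fibration over $BC_p$ can be multiplied by any $p$-adic integer. Our main result covers all such coefficients. Write $\Phi^HV$ for the geometric fixed points of the Borel-complete $G$-spectrum $F(EG_+,V)$, and call a spectrum \emph{$\Sph_p$-finite} if it is built from finitely many $p$-complete spheres.

\begin{thm}\label{main}
Let $G$ be a finite group, and let $V$ be an $\Sph_p$-finite spectrum with an arbitrary homotopy coherent action of $G$.
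\begin{enumerate}
\item If $G$ is a $p$-group, then $\Phi^HV$ is $\Sph_p$-finite for every subgroup $H$, and $V^{hG}$ has a finite filtration with quotients $(\Phi^HV)_{hW_GH}$.
\item For any $G$, the groups $\pi_n(V^{hG})$ are finitely generated over $\Z_p$, and they vanish for $n\ll0$.
\end{enumerate}
\end{thm}

The proof builds $\Phi^GV$ out of pieces whose cohomology is de Rham homology of a hyperplane complement in characteristic $p$. The answer is often not what a fixed set could give. In Proposition \ref{prank} we construct actions of $C_p\times C_p$ on the sphere spectrum for which the Euler characteristic of $\Phi^GV$ is minus the $p$-rank of a hyperelliptic curve. In genus one, it detects whether the curve is supersingular.

For a cyclic group of prime order we get a classification. Let $L$ be a nontrivial irreducible real representation of $C_p$. For $\lambda\in\Z_p$, let $\tw\lambda$ be the sphere spectrum with the action determined by the virtual bundle $\lambda(L-\dim L)$. Let $\St$ be the Verdier quotient of the category of finite spectra with $C_p$-action by the perfect $\Sph[C_p]$-modules.

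\begin{thm}\label{cyclic}
Let $\lambda$ run over a set of representatives for $\Z_p/\Z$. The functors $V\mapsto(V\otimes\tw{-\lambda})^{tC_p}$ give an equivalence
\[ \St\simeq\bigoplus_{\Z_p/\Z}\Perf(\Sph_p). \]
In particular, every finite spectrum with $C_p$-action is a retract of one built from finitely many cells of the form $\Sph[C_p]$ and $\tw\lambda$. The classes $\lambda\in\Z_p/\Z$ that are needed are determined by the Steenrod operations on $H^*(V_{hC_p};\F_p)$.
\end{thm}

We apply this to the convergence question. The \emph{Swan theory} $\Sw(X)$ of a space $X$ is the algebraic $K$-theory of parametrized spectra over $X$ with finite fibers. Its tower is constant from the first stage on, so convergence is a question about the coassembly map
\[ \alpha:\Sw(BG)\ra F(BG_+,A(*)). \]
This map is studied in \cite{coassembly}, where $\Sw(BG)$ is partly computed, and it is compared with a homotopy limit map in \cite{MM}. The theorems of Atiyah--Segal and Carlsson suggest that $\alpha$ might be a completion. It is not.

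\begin{thm}\label{swan}
\begin{enumerate}
\item There is a cofiber sequence
\[ K(\Sph[C_p])\ra\Sw(BC_p)\ra\bigoplus_{\Z_p/\Z}K(\Sph_p), \]
and $\pi_0\Sw(BC_p)\cong K_0(\Z[C_p])\oplus\Z[\Z_p/\Z]$.
\item Let $G$ be a finite group of order divisible by $p$. The kernel of $\pi_0\alpha$ contains a free abelian group of rank $2^{\aleph_0}$. This group injects into $\pi_0$ of the $p$-completion of $\Sw(BG)$, and into the completion of $\pi_0\Sw(BG)$ at the augmentation ideal of the Burnside ring.
\end{enumerate}
\end{thm}

All three theorems rest on one algebraic fact. Let $\A$ be the Steenrod algebra, let $R$ be the cohomology of an elementary abelian $p$-group with its Euler classes inverted, and let $\D$ be the ring of differential operators on $R$. We construct an isomorphism of algebras
\begin{equation}\label{key}
R\rtimes\A\cong\D\otimes\A .
\end{equation}

\begin{rmk}
For untwisted coefficients, the Ext calculation that we deduce from (\ref{key}) is due to Lin, Davis, Mahowald and Adams \cite{LDMA} for $C_2$, to Gunawardena for $C_p$, and to Adams, Gunawardena and Miller \cite{AGM} in general. Our induction on $G$ follows Carlsson \cite{Car} and Caruso, May and Priddy \cite{CMP}. For actions on spaces, finiteness of homotopy fixed points can be studied with Lannes' functor \cite{Lan,DW}; that method uses instability, which our modules lack. Categories like $\St$ are studied by Krause \cite{Kra}, and $\pi_0\Sw$ by Clausen, Mathew, Naumann and Noel \cite{CMNN}. The polynomials that define (\ref{key}) are familiar from M\`ui's description of the total Steenrod power \cite{Mui}. Our exponents are those of stratified bundles \cite{Gie}, and the count in Proposition \ref{finite} is Bernstein's, which Bavula \cite{Bav} adapted to characteristic $p$. We do not know of an earlier appearance of (\ref{key}) or of the three theorems.
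\end{rmk}

Section 2 gives a criterion for an inverse limit to be $\Sph_p$-finite and states the algebraic theorem. Section 3 deduces Theorem \ref{main}. Section 4 proves Theorem \ref{cyclic}, works out the rank two example, and returns to gauge groups. Sections 5 and 6 prove the algebraic theorem and do not depend on the topology. Section 7 proves Theorem \ref{swan}.

\section{Finite spectra and Steenrod modules}

Fix a prime $p$ and let $\F=\F_p$. Cohomology has coefficients in $\F$. Vector spaces are $\Z$-graded and obey the Koszul sign rule. Put $d=2$ if $p$ is odd and $d=1$ if $p=2$. We write formulas for odd $p$. At $p=2$ one deletes the Bockstein and everything involving the odd variables $u_i$, $w$, $\tau$ and $\sigma$, and reads $\mathrm{Sq}^i$ for $P^i$.

An action of $G$ on a spectrum means a functor from $BG$ to the $\infty$-category of spectra. The $\Sph_p$-finite spectra are the perfect modules over the $p$-complete sphere $\Sph_p$. We say that a spectrum has \emph{finite type} if it is bounded below and its homotopy groups are finitely generated $\Z_p$-modules. Such a spectrum is $p$-complete. The homotopy orbits of a finite group acting on an $\Sph_p$-finite spectrum have finite type.

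\begin{prop}[Recognition of finite spectra]\label{recognition}
Let $\{Y_n\}$ be a tower of spectra of finite type, with homotopy limit $Y$, and put $N=\colim H^*(Y_n)$. Suppose that $K$ is a finite-dimensional $\A$-module, and that an $\A$-linear map $N\to K$ induces an isomorphism on $\Ext^{*,*}_\A(-,\F)$. Then $Y$ is $\Sph_p$-finite and $H^*(Y)\cong K$.
\end{prop}

\begin{proof}
The inverse limit of the Adams spectral sequences of the $Y_n$ converges strongly to $\pi_*Y$ and has $E_2=\Ext_\A^{*,*}(N,\F)$; see \cite{CMP} or \cite[Prop.~2.2]{LNR}. We show by induction on $\dim K$ that $Y$ is $\Sph_p$-finite and that $N\to H^*(Y)$ is an isomorphism on $\Ext_\A(-,\F)$. If $K=0$ then $Y$ is contractible.

Otherwise let $m$ be the lowest degree of $K$, and choose a surjection $K\to\Sigma^m\F$ with kernel $K'$. The $E_2$-page vanishes in stems below $m$. So the nonzero composite $N\to\Sigma^m\F$ is a permanent cycle, and is induced by a map $\Sigma^m\Sph_p\to Y$. The cofibers $Y_n'$ of the maps $\Sigma^m\Sph_p\to Y_n$ have $\colim H^*(Y_n')=N'$, the kernel of $N\to\Sigma^m\F$. By the five lemma, $N'\to K'$ is an Ext-isomorphism. The inductive hypothesis and the five lemma now give both claims for $Y$.

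Every finite-dimensional $\A$-module has a filtration by shifts of $\F$. Therefore $K$ and $H^*(Y)$ both corepresent $\Hom_\A(N,-)$ on such modules, so they are isomorphic.
\end{proof}

Let $E=(C_p)^r$ with $r\geq1$, and write
\[ S=H^*(BE)=\F[x_1,\dots,x_r]\otimes\Lambda(u_1,\dots,u_r),\qquad |x_i|=d,\quad|u_i|=1 . \]
Let $e$ be the product of all the nonzero linear forms in the $x_i$, and let $R=S[e^{-1}]$. Any given Steenrod operation commutes with $e^{p^n}$ for large $n$, so $\A$ acts on $R$.

\begin{df}
\begin{itemize}
\item A \emph{Steenrod module} over $R$ is an $R$-module $N$ with an action of $\A$ satisfying the Cartan formula. Equivalently, it is a module over the smash product algebra $\B=R\rtimes\A$.
\item A \emph{lattice} in $N$ is a finitely generated, $\A$-stable $S$-submodule $M$ with $M[e^{-1}]=N$.
\item Write $y=(x,u)$. For $\alpha\in\mathbb N^r\times\{0,1\}^r$, define operators $\dd\alpha$ on $R$ by the Taylor formula $h(y+\epsilon)=\sum_\alpha\epsilon^\alpha\dd\alpha h$. Let $\D$ be the algebra of operators generated by $R$ and the $\dd\alpha$. The $\dd\alpha$ are a basis of $\D$ as a left or as a right $R$-module.
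\item The \emph{de Rham homology} of a $\D$-module $N$ is
\[ \DR(N)=N\Big/\sum_{\alpha\neq0}\dd\alpha N . \]
\end{itemize}
\end{df}

For a nonzero linear form $\ell$ and $\lambda\in\Z_p$, let $R\ell^\lambda$ be the free $R$-module on a symbol $\ell^\lambda$, which we place in degree $0$. It is a Steenrod module, with total power $P(\ell^\lambda)=(1+\ell^{p-1})^\lambda\ell^\lambda$ and $\beta\ell^\lambda=0$. It is also a $\D$-module, by the binomial series
\[ \ell(y+\epsilon)^\lambda=\bigl(1+\ell(\epsilon)/\ell\bigr)^\lambda\ell^\lambda . \]

\begin{thm}\label{algebra}
Every Steenrod module $N$ over $R$ has a natural $\D$-module structure extending its $R$-module structure, and $\DR(N)$ is naturally an $\A$-module. Moreover:
\begin{enumerate}
\item The $\D$-module structure is compatible with shifts and with $\otimes_R$. On $R\ell^\lambda$ it is the one just described.
\item If $N$ has a lattice, then $\DR(N)$ is finite-dimensional.
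\item If $N$ has a lattice, there is an $\A$-linear map $N\to\DR(N)$ that induces an isomorphism on $\Ext_\A^{*,*}(-,\F)$.
\end{enumerate}
\end{thm}

The map in (3) is not in general the quotient map. We prove the theorem in Sections \ref{operators} and \ref{derham}.

\section{The finiteness theorem}

Let $Q$ be a nontrivial $p$-group and let $\bar\rho$ be its reduced complex regular representation. For a spectrum $V$ with $Q$-action, define
\[ \Psi_Q(V)=\holim_n\,(S^{-n\bar\rho}\otimes V)_{hQ}, \]
where the maps in the tower come from $S^0\to S^{\bar\rho}$. When $Q=E$ is elementary abelian, put $N(V)=H^*(V_{hE})[e^{-1}]$.

\begin{prop}\label{psi}
Let $V$ be an $\Sph_p$-finite spectrum with $Q$-action. If $Q$ is not elementary abelian, then $\Psi_Q(V)\simeq0$. If $Q$ is elementary abelian, then $\Psi_Q(V)$ is $\Sph_p$-finite and
\[ H^*(\Psi_Q(V))\cong\DR(N(V)). \]
\end{prop}

\begin{proof}
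By the Thom isomorphism, the colimit of the cohomology of the tower is $H^*(V_{hQ})$ with the Euler class of $\bar\rho$ inverted. This class restricts to zero on every proper subgroup. If $Q$ is not elementary abelian, it is therefore nilpotent by Quillen's detection theorem \cite{Qui}, and Proposition \ref{recognition} applies with $K=0$.

If $Q=E$, the Euler class is $e$, or $e^2$ when $p=2$. So the colimit is the Steenrod module $N(V)$. The complex $\F\otimes V$ is built from finitely many shifts of the trivial $\F[E]$-module, so $H^*(V_{hE})$ is finitely generated over $S$. Its image in $N(V)$ is a lattice. Now apply Theorem \ref{algebra} and Proposition \ref{recognition}.
\end{proof}

We recall the isotropy filtration \cite[Ch.~V]{LMS}. Choose a maximal chain of families of subgroups of $G$. Then for every genuine $G$-spectrum $X$, the fixed point spectrum $X^G$ has a finite filtration, natural in $X$, with one quotient $(\Phi^HX)_{hW_GH}$ for each conjugacy class of subgroups.

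\begin{prop}\label{filtration}
Let $G$ be a nontrivial $p$-group acting on a spectrum $V$. There is a finite filtration of the zero spectrum whose possibly nonzero quotients are $\Phi^GV$ and the spectra $\Psi_{G/H}(\Phi^HV)$, one for each proper normal subgroup $H$.
\end{prop}

\begin{proof}
Let $\bar\rho$ be the reduced complex regular representation of $G$, and put $X_n=S^{-n\bar\rho}\otimes F(EG_+,V)$. The space $S^{\infty\bar\rho}$ is nonequivariantly contractible, so
\[ \holim_nX_n^G\simeq\Map(S^{\infty\bar\rho},V)^{hG}\simeq0 . \]
The isotropy filtrations of the $X_n^G$ give a finite filtration of this limit, with quotients
\[ \holim_n\,(S^{-n\bar\rho^H}\otimes\Phi^HV)_{hW_GH}. \]
For $H=G$ this is $\Phi^GV$. For a proper normal subgroup $H$ it is $\Psi_{G/H}(\Phi^HV)$, since $\bar\rho^H$ is the reduced regular representation of $G/H$. If $H$ is not normal, its normalizer is a proper subgroup, and so fixes a nonzero vector of $\bar\rho$. Then $S^0\to S^{\bar\rho^H}$ is $W_GH$-equivariantly null, and the limit vanishes.
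\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For (1), induct on the order of $G$; the trivial group is clear. The spectrum $\Phi^HV$ depends only on the restriction of the action to $H$, so it is $\Sph_p$-finite for proper $H$. By Proposition \ref{psi}, every quotient in Proposition \ref{filtration} other than $\Phi^GV$ is $\Sph_p$-finite. The total spectrum is zero, so $\Phi^GV$ is $\Sph_p$-finite too. The filtration of $V^{hG}$ is the isotropy filtration. In particular $V^{hG}$ has finite type.

For (2), let $G_p$ be a Sylow $p$-subgroup. The equivariant composite
\[ V\ra V\otimes\Sigma^\infty_+(G/G_p)\ra V \]
of the transfer and the projection is multiplication by $[G:G_p]$ on the underlying spectrum, and so is an equivalence. Therefore $V^{hG}$ is a retract of $V^{hG_p}$.
\end{proof}

\section{Examples and calculations}

\subsection{The group of order $p$}

Take $r=1$. The representation $L$ has dimension $d$, and we may take $x$ to be its Euler class. The group $\widetilde{KO}{}^0(BC_p)$ is the inverse limit of the finite $p$-groups given by the even skeleta. So $\lambda(L-d)$ is defined for $\lambda\in\Z_p$, and its stable spherical fibration is $\tw\lambda$. We have $\tw\lambda\otimes\tw\mu\simeq\tw{\lambda+\mu}$.

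On any finite subcomplex of $BC_p$, the fibration $\tw\lambda$ agrees with $\tw n=\Sigma^{-dn}S^{nL}$ for every integer $n$ close enough to $\lambda$. Its Thom class therefore has the same Steenrod operations as the symbol $x^\lambda$, and
\begin{equation}\label{thom}
N(V\otimes\tw\lambda)\cong N(V)\otimes_RRx^\lambda .
\end{equation}

\begin{lem}\label{exponents}
A $\D$-module that is finitely generated over $R$ is a finite sum of shifts of modules $Rx^\lambda$. If $\lambda\notin\Z$ then $\DR(Rx^\lambda)=0$. If $\lambda\in\Z$ then $\DR(Rx^\lambda)$ is one-dimensional, in degree $-1-d\lambda$.
\end{lem}

\begin{proof}
The operators $u$ and $\partial_u$ generate a matrix algebra, so the module is $\Lambda(u)\otimes N_0$ with $N_0=\ker\partial_u$. Write $\dd j$ for the divided derivatives in $x$. The operator $x^j\dd j$ has degree zero and multiplies $x^n$ by $\binom nj$. By Mahler's theorem, these operators span an algebra isomorphic to the locally constant functions $\Z_p\to\F$. A finite-dimensional module over this algebra has a basis of eigenvectors, with eigenvalues given by evaluation at points $\lambda\in\Z_p$. Choose such bases for $N_0$ in degrees $0,\dots,d-1$. Together they form an $R$-basis of the module, and each one generates a shift of some $Rx^\lambda$.

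For $\mu\in\lambda+\Z$ we have
\[ \dd jx^{\mu+j}=(-1)^j\binom{-\mu-1}{j}x^\mu . \]
These coefficients vanish mod $p$ for all $j\geq1$ exactly when $\mu=-1$. So the only class that can survive in $\DR$ is $ux^{-1}$, which is $ux^{-1-\lambda}$ times the generator.
\end{proof}

Let $V$ be a finite spectrum with $C_p$-action. The \emph{exponents} of $V$ are the classes in $\Z_p/\Z$ of the $\lambda$ that occur in $N(V)$. The Tate spectrum $V^{tC_p}$ is unchanged by $p$-completing $V$ \cite[Lem.~I.2.9]{NS}, so it is $\Sigma\Psi_{C_p}(V^\wedge_p)$ by Proposition \ref{filtration}. Combining Proposition \ref{psi}, (\ref{thom}) and Lemma \ref{exponents} gives the following.

\begin{cor}\label{multiplicity}
The spectrum $(V\otimes\tw{-\lambda})^{tC_p}$ is $\Sph_p$-finite. The dimension of its cohomology is the multiplicity of $\lambda$ as an exponent of $V$.
\end{cor}

In particular $\tw\lambda^{tC_p}\simeq0$ for $\lambda\notin\Z$. For $\lambda=0$ we recover the theorem of Lin and Gunawardena that $\Sph^{tC_p}\simeq\Sph_p$.

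\begin{proof}[Proof of Theorem \ref{cyclic}]
The mapping spectra in $\St$ are
\[ \hom(V,W)\simeq(V^\vee\otimes W)^{tC_p}. \]
Indeed, by \cite[Thm.~I.3.3]{NS} the left side is the filtered colimit of $(V^\vee\otimes W/P)^{hC_p}$ over the perfect modules $P$ mapping to $W$. The norm is an equivalence on $V^\vee\otimes P$, and the colimit of the $P$ is $W$.

It follows that $\tw\lambda$ has endomorphism ring $\Sph_p$ in $\St$, and that $\hom(\tw\lambda,\tw\mu)\simeq0$ when $\lambda-\mu\notin\Z$. The stable subcategory $\mathcal T_\lambda$ generated by $\tw\lambda$ is thus the category of finite cell $\Sph_p$-modules. This is all of $\Perf(\Sph_p)$, because $\Z_p$ is local. The $\mathcal T_\lambda$ are mutually orthogonal, and it remains to show that they generate $\St$.

Let $V$ be any object. By Corollary \ref{multiplicity}, $\hom(\tw\lambda,V)$ is perfect over $\Sph_p$, and is zero for all but finitely many representatives $\lambda$. So there are objects $V_\lambda\in\mathcal T_\lambda$, almost all zero, and a map $\bigoplus V_\lambda\to V$ that is an equivalence on every $\hom(\tw\lambda,-)$. Its cofiber $V'$ has no exponents, which means that $N(V')=0$. For any $W$, the complex $\F\otimes W$ is built from finitely many shifts of the trivial module, so $N(W\otimes V')=0$ as well. Take $W=V'^\vee$. Then Corollary \ref{multiplicity} gives $\hom(V',V')\simeq0$, so $V'$ is zero in $\St$.
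\end{proof}

\subsection{A group of rank two}

Let $p$ be odd and $E=C_p\times C_p$. For each $a\in\mathbb P^1(\F)$ choose a linear form $\ell_a$ vanishing at $a$. It is the Euler class of a representation $L_a$ pulled back from $C_p$, and the kernels $H_a$ are the $p+1$ subgroups of order $p$.

Choose a subset $B\subset\mathbb P^1(\F)$ with $2n\geq2$ elements, and put $h=\prod_{a\in B}\ell_a$. Let $Y$ be the double cover $t^2=h$ of $\mathbb P^1$, a curve of genus $n-1$. Let $V$ be the sphere spectrum with the action of $E$ given by $-\frac12\sum_{a\in B}(L_a-2)$.

\begin{prop}\label{prank}
The Euler characteristic of $H^*(\Phi^EV^\wedge_p)$ is $-\gamma$, where $\gamma$ is the $p$-rank of $Y$.
\end{prop}

\begin{proof}
By Proposition \ref{filtration}, it is enough to compute the Euler characteristics of $\Psi_E(V^\wedge_p)$ and of the $\Psi_{E/H_a}(V^{tH_a})$.

We have $N(V)=Rh^{-1/2}$. Let $R_0=\F[x_1,x_2][e^{-1}]$. The odd variables only shift $\DR$ by two, so we consider $R_0h^{-1/2}$. Let $\kappa$ be the Cartier operator on $R_0$. It satisfies $\kappa(b^pc)=b\,\kappa(c)$, and among the monomials with both exponents in $[0,p)$ it sends $(x_1x_2)^{p-1}$ to $1$ and the others to $0$.

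Put $q=p^j$. The $\dd\alpha$ with $\alpha\neq0$ and all $\alpha_i<q$ annihilate $h^{-q/2}$. The quotient of $R_0h^{-1/2}$ by their images is therefore identified with $R_0$ by the map $bh^{-1/2}\mapsto\kappa^j(bh^{(q-1)/2})$. So the de Rham homology is the colimit of $R_0$ under iteration of
\[ C(b)=\kappa(bh^{(p-1)/2}). \]
This operator divides $\deg b+2-n$ by $p$, where $\deg$ is polynomial degree. Only degree $n-2$ survives. In that degree, $b\mapsto b(x,1)\,dx/t$ identifies $R_0$ with the anti-invariant forms on $Y$ that are regular away from the fibers over $\mathbb P^1(\F)$. It identifies $C$ with the Cartier operator of $Y$.

The Cartier operator lowers the order of any multiple pole, is bijective on residues, and has stable rank $\gamma$ on the regular forms, all of which are anti-invariant. The anti-invariant residues contribute one dimension for each $a\notin B$. Hence $\Psi_E(V^\wedge_p)$ has cohomology of dimension $\gamma+p+1-2n$, in an even degree.

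If $a\in B$, the restriction of $V$ to $H_a$ has exponent $-(2n-1)/2$, so $V^{tH_a}\simeq0$. If $a\notin B$, its localized cohomology is $Rx^{-n}$, so $J=V^{tH_a}$ is a $p$-complete sphere of dimension $2n$. In this case the restriction lies in the thick subcategory generated by $\Sph$ and $\Sph[H_a]$, by Theorem \ref{cyclic}. So the equivariant map $J\otimes J\to(V\otimes V)^{tH_a}$ is a $p$-adic equivalence.

Now $V\otimes V=\Sigma^{4n}S^{-\sum_{b\in B}L_b}$, and $H_a$ fixes no nonzero vector in these $L_b$. So $(V\otimes V)^{tH_a}$ is $\Sigma^{4n}\Sph_p$ with trivial action of $E/H_a$. Since $p$ is odd, the Cartan formula shows that the positive-degree Steenrod operations vanish on the Thom class of $J$. By Lemma \ref{exponents}, $\Psi_{E/H_a}(J)$ is an odd-dimensional sphere. These $p+1-2n$ spheres cancel the residues in the Euler characteristic, and the formula follows.
\end{proof}

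\begin{rmk}
A fixed set has at most as much mod $p$ homology as the whole space. Corollary \ref{multiplicity} preserves this inequality for $C_p$, while Proposition \ref{prank} breaks it in rank two whenever $\gamma>1$. We do not attempt a classification like Theorem \ref{cyclic} for larger groups.
\end{rmk}

\subsection{Gauge groups}

Let $G$ be any finite group, let $B$ be a CW model for $BG$, and let $\mathcal E\to B$ be an ex-fibration with homotopy finite fibers. Let $P_nF$ be the finitary form of the tower of $F(X)=\Sigma^\infty\Map_B(X,\mathcal E)$ constructed in \cite[\S3]{tower}. When $\mathcal E$ is the adjoint bundle of a principal bundle, with a disjoint section added, this is the tower of the gauge group.

\begin{cor}
For every $n$, the $p$-completion of $P_nF(B\amalg B)$ has finite type.
\end{cor}

\begin{proof}
By \cite[\S3.3]{tower}, the $n$th layer is the spectrum of $\Sigma_n$-equivariant sections of the $n$th external smash power of $\Sigma^\infty_B\mathcal E$ that vanish on the fat diagonal $\Delta\subset B^n$. Since $\Sigma_n$ acts freely off $\Delta$, we may use homotopy fixed points. The preimage $\tilde\Delta$ of $\Delta$ in $EG^n$ is homotopy finite: it is the homotopy colimit, over the nondiscrete partitions $\pi$, of the finite sets $G^n/G^\pi$. The layer is
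\[ \Map\bigl(EG^n/\tilde\Delta,\ \Sigma^\infty\mathcal E_b^{\wedge n}\bigr)^{h(G\wr\Sigma_n)}, \]
and Theorem \ref{main} applies to its $p$-completion.
\end{proof}

\section{Steenrod operations as differential operators}\label{operators}

We construct (\ref{key}) by describing the modules over each side in terms of a groupoid. Throughout, $T$ denotes a graded-commutative $\F$-algebra, and homomorphisms preserve degree.

\subsection{Two groupoids}

Let $\G(T)$ be the group, under composition, of the transformations
\[ g(z,w)=(f(z),\,w+\tau(z)),\qquad f(z)=z+\sum_{j\geq1}\xi_jz^{p^j},\qquad\tau(z)=\sum_{j\geq0}\tau_jz^{p^j}, \]
that have coefficients in $T$ and are homogeneous for $|z|=d$, $|w|=1$. By Milnor's theorem \cite{Mil}, $\G(T)$ is the set of algebra maps from the dual Steenrod algebra $\A_*$ to $T$. Let $\Gh(T)$ be the subgroup where the $\xi_j$ and $\tau_j$ are nilpotent and almost all zero. It consists of the maps that vanish in all but finitely many degrees, that is, of the grouplike elements of $T\otimes\A$.

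An $\A$-module structure on $N$ is therefore the same as a $T$-linear right action $g\mapsto g^*$ of $\Gh(T)$ on $T\otimes N$, natural in $T$. One recovers the operations by taking $T$ to be a truncation of $\A_*$. If $N$ is finite-dimensional, the action extends to all of $\G(T)$. On $R$, with a suitable sign convention for the $\tau_j$, it is given by
\[ g^*x_i=f(x_i),\qquad g^*u_i=u_i+\tau(x_i). \]

Let $U(T)$ be the set of algebra maps $R\to T$. We write its points as $y=(x_i,u_i)_{i\leq r}$, and let $\Gh(T)$ act on each pair $(x_i,u_i)$. For an $R$-module $N$, write $N_y=T\otimes_RN$.

\begin{df}
Define two groupoids with object set $U(T)$.
\begin{itemize}
\item In $\mathcal X(T)$, an arrow $y\to y'$ is an element $g\in\Gh(T)$ with $gy=y'$.
\item In $\mathcal Y(T)$, an arrow $y\to y'$ is any element $\bar g\in\Gh(T)$, provided that $y'-y$ has nilpotent coordinates. Otherwise there are no arrows.
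\end{itemize}
A \emph{module} over either groupoid is an $R$-module $N$ with a $T$-linear isomorphism $N_{y'}\to N_y$ for each arrow $y\to y'$, natural in $T$ and compatible with composition.
\end{df}

The Cartan formula says exactly that $g^*$ descends to a map $N_{gy}\to N_y$. Conversely, such maps determine $g^*$, by using the tautological point of $U(T\otimes R)$. So the modules over $\mathcal X$ are the $\B$-modules.

The groupoid $\mathcal Y$ is the product of the group $\Gh$ and the relation of being infinitesimally close. A module over that relation is a stratification, or equivalently a $\D$-module \cite[\S2]{BO}. The map $N_{y'}\to N_y$ is
\[ v\longmapsto\sum_\alpha(y'-y)^\alpha\dd\alpha v, \]
and this dictionary works in the same way for the odd coordinates. So the modules over $\mathcal Y$ are the $\D\otimes\A$-modules.

\subsection{The isomorphism}

Fix $y\in U(T)$. The Moore determinant $\det(x_i^{p^{j-1}})$ is a product of nonzero linear forms, so it is a unit. An additive polynomial of degree less than $p^r$ can therefore be given arbitrary values at $x_1,\dots,x_r$, and is determined by them. Let $\sigma_y$ be the one with $\sigma_y(x_i)=u_i$. Let
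\[ \wp_y(z)=z\prod_{\ell\neq0}\bigl(1-z/\ell(y)\bigr), \]
where $\ell$ runs over the nonzero linear forms. This polynomial is additive of degree $p^r$, has invertible leading coefficient, and vanishes at each $x_i$. Define $q_y\in\G(T)$ by
\[ q_y(z,w)=(\wp_y(z),\,w-\sigma_y(z)). \]
One can think of $q_y$ as the quotient by the subgroup generated by the points $(x_i,u_i)$.

\begin{prop}\label{groupoids}
The formula $\bar g=q_{y'}\,g\,q_y^{-1}$ defines an isomorphism $\mathcal X(T)\cong\mathcal Y(T)$ that is the identity on objects and is natural in $T$.
\end{prop}

\begin{proof}
The formula respects composition, and for fixed $y,y'$ it is a bijection of $\G(T)$. Neither groupoid has an arrow $y\to y'$ unless $y'-y$ is nilpotent, so assume that it is. Writing $g=(f,\tau)$ and $\bar g=(\bar f,\bar\tau)$, the formula reads
\begin{equation}\label{components}
\bar f\circ\wp_y=\wp_{y'}\circ f,\qquad\bar\tau\circ\wp_y=\tau+\sigma_y-\sigma_{y'}\circ f .
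\end{equation}

Suppose that $g\in\Gh(T)$ and $gy=y'$. Both right-hand sides in (\ref{components}) are additive polynomials that vanish at the $x_i$. By the division algorithm, each is an additive polynomial composed with $\wp_y$, plus an additive remainder of degree less than $p^r$. The remainder vanishes at the $x_i$, so it is zero. Thus $\bar f$ and $\bar\tau$ are polynomials. Modulo nilpotents we have $g=1$ and $y'=y$, hence $\bar g=1$. So $\bar g\in\Gh(T)$.

Conversely, suppose that $\bar g\in\Gh(T)$. Write $\wp_{y'}=z-\pi$, so that $\pi$ involves only $z^{p^j}$ with $j\geq1$. Put $\psi=\bar f\circ\wp_y-\wp_{y'}$, a polynomial with nilpotent coefficients. The first equation in (\ref{components}) has the solution
\begin{equation}\label{series}
f-z=\psi+\pi\circ\psi+\pi\circ\pi\circ\psi+\cdots .
\end{equation}
The coefficients of the successive terms lie in successive Frobenius powers of a nilpotent ideal, so the sum is finite. The second equation then shows that $\tau$ is a polynomial. Hence $g\in\Gh(T)$.

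It remains to check that $gy=y'$. The element $\delta=f(x_i)-x_i'$ is nilpotent, and $\wp_{y'}(\delta)=0$ by (\ref{components}). So $\delta=\pi(\delta)$, which forces $\delta=0$. Evaluating the second equation at $x_i$ now gives $u_i+\tau(x_i)=u_i'$.
\end{proof}

\begin{cor}\label{iso}
There is an algebra isomorphism $\B\cong\D\otimes\A$ with the following properties.
\begin{enumerate}
\item It is the identity on $R$.
\item Its composite with the augmentation $\D\otimes\A\to\D$ is the action of $\B$ on $R$.
\item Let $N$ be a $\B$-module and $K$ a finite-dimensional $\A$-module. Then there is a natural isomorphism of $\A$-modules $\DR(K\otimes N)\cong K\otimes\DR(N)$.
\end{enumerate}
Here $\A$ acts on de Rham homology through the second factor of $\D\otimes\A$, and it acts diagonally on tensor products.
\end{cor}

\begin{proof}
Proposition \ref{groupoids} identifies the two categories of modules without changing the underlying $R$-modules. An algebra is the graded endomorphism ring of the forgetful functor on its modules, so we get the isomorphism and (1). On the module $R$ every arrow acts as the identity of $T$. Over $\mathcal Y$ this is the standard, faithful $\D$-module with trivial action of $\A$, which gives (2).

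For (3), note that $q_y^*$ is defined on $T\otimes K$. An arrow $g:y\to y'$ acts there by
\[ g^*=q_y^*\,\bar g^*\,(q_{y'}^*)^{-1}. \]
So the maps $q_y^*\otimes1$ identify $K\otimes N$ with the $\mathcal Y$-module in which the arrow acts on the factor $K$ by $\bar g^*$. In that module $\D$ acts only on $N$, and $\A$ acts diagonally.
\end{proof}

This defines the structures in Theorem \ref{algebra}, and they are compatible with shifts and tensor products by construction. On $R\ell^\lambda$ we have
\[ g^*\ell^\lambda=\bigl(\ell(gy)/\ell(y)\bigr)^\lambda\,\ell^\lambda . \]
This is clear for $\lambda\in\Z$, and both sides are locally constant in $\lambda$. So an arrow $y\to y+\epsilon$ acts by the binomial series, which proves Theorem \ref{algebra}(1).

\section{De Rham homology}\label{derham}

\subsection{Finiteness}

\begin{lem}\label{growth}
There is a constant $c$ such that $\dd\alpha M\subset e^{-c|\alpha|}M$ for every $\alpha$ and every $\A$-stable $S$-submodule $M$ of a Steenrod module.
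\end{lem}

\begin{proof}
Work over $R[[\epsilon]]$, meaning over each of its quotients by a power of the ideal $(\epsilon)$. Let $y$ be the tautological point, let $y'=y+\epsilon$, and let $g:y\to y'$ be the arrow with $\bar g=1$. Then $\sum\epsilon^\alpha\dd\alpha v=g^*v$. The right side is a combination of Steenrod operations on $v$, with monomials in the coefficients $\xi_j,\tau_j$ of $g$ as scalars.

Let $\mathcal O_c\subset R[[\epsilon]]$ be the subring of series whose $\epsilon^\alpha$ coefficient lies in $e^{-c|\alpha|}S$. Let $J_c$ be the ideal of such series with zero constant term. It suffices to find $c$ with $\xi_j,\tau_j\in J_c$ for all $j$.

Choose $m$ so that the coefficients of $\wp_y$ and $\sigma_y$ lie in $e^{-m}S$, and put $c=2m+1$. If $h\in e^{-m}S$ then $\dd\alpha h\in e^{-m-|\alpha|}S$. Hence
\[ h(y')\in e^{-m}\mathcal O_c,\qquad h(y')-h(y)\in e^mJ_c . \]
In the notation of (\ref{series}), the coefficients of $\psi$ thus lie in $e^mJ_c$ and those of $\pi$ lie in $e^{-m}\mathcal O_c$. Composition with $\pi$ preserves the property of having coefficients in $e^mJ_c$, because $pm-m\geq m$. So $f-z$ has coefficients in $e^mJ_c$. Finally, (\ref{components}) gives
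\[ \tau=(\sigma_{y'}-\sigma_y)+\sigma_{y'}\circ(f-z), \]
which has coefficients in $J_c$.
\end{proof}

\begin{prop}\label{finite}
If $N$ has a lattice $M$, then $\DR(N)$ is finite-dimensional.
\end{prop}

\begin{proof}
Let $v_1,\dots,v_m$ be homogeneous elements of $N$ that are linearly independent in $\DR(N)$. We claim that the elements $\dd\alpha v_i$, where $\alpha\in\mathbb N^r$ involves only the variables $x$, are linearly independent in $N$. The Leibniz rule gives integration by parts:
\[ h\,\dd\alpha v=(-1)^{|\alpha|}(\dd\alpha h)\,v\quad\text{in }\DR(N). \]
Given a nontrivial linear relation, choose $\alpha_0$ of least total degree occurring in it, multiply by $x^{\alpha_0}$, and pass to $\DR(N)$. Only the terms with $\alpha=\alpha_0$ remain. They give a nontrivial relation among the $v_i$, which proves the claim.

Choose $j$ and $t_0$ so that the $v_i$ lie in $e^{-j}M$ and have degree at most $t_0$. The submodule $e^{-j}M$ is $\A$-stable, since $g^*e$ is $e$ times a unit of $T\otimes S$. By Lemma \ref{growth}, for every $n$ the elements
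\[ e^{j+cn}\,\dd\alpha v_i,\qquad|\alpha|\leq n, \]
lie in $M$. There are $m\binom{n+r}{r}$ of them, they are linearly independent, and they have degree at most $t_0+(j+cn)|e|$.

Since $M$ is finitely generated over $S$, there is a constant $C$ with $\dim M^{\leq t}\leq Ct^r$ for large $t$. Letting $n\to\infty$ gives $m\leq r!\,C\,(c|e|)^r$.
\end{proof}

This proves Theorem \ref{algebra}(2).

\subsection{The Ext calculation}

Let $I=\sum_{\alpha\neq0}\dd\alpha\D$, which equals $\bigoplus_{\alpha\neq0}\dd\alpha R$. Let $\omega=\D/I$. This right $\D$-module is free over $R$ on the class of $1$, and $\DR(N)=\omega\otimes_\D N$.

\begin{lem}\label{flat}
The right $\D$-module $\omega$ is flat.
\end{lem}

\begin{proof}
Let $R_n=\F[x_1^{p^n},\dots,x_r^{p^n}][e^{-p^n}]$. The ring $R$ is free of finite rank over $R_n$, and $\D$ is the union of the graded matrix algebras $\D_n=\operatorname{End}_{R_n}(R)$. Since $\omega$ is free over $R_n$, it is projective over $\D_n$ by Morita theory. Tor commutes with the union.
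\end{proof}

\begin{lem}\label{residue}
Every element $a\in\A$ of positive degree acts on $R$ by an operator in $I$.
\end{lem}

\begin{proof}
By the Taylor formula for $g^*$, the operator has coefficients in $S$. So it has the form $h+\sum_{\alpha\neq0}\dd\alpha h_\alpha$ with $h,h_\alpha\in S$, and we must show that $h=0$.

On $S'=S[(x_1\cdots x_r)^{-1}]$, let $\Res$ be the coefficient of $u_1\cdots u_r/x_1\cdots x_r$. It vanishes on the image of each $\dd\alpha$ with $\alpha\neq0$. It is also $\A$-linear, as a map to a shift of $\F$. Indeed, it is a tensor product of residues in one variable. There the Bockstein has image in even degrees, and for $i>0$ the relevant coefficient of $P^i$ is
\[ \binom{-1-i(p-1)}{i}=(-1)^i\binom{ip}{i}\equiv0\pmod p . \]
It follows that $\Res(hs)=\Res(as)=0$ for all $s\in S'$. Hence $h=0$.
\end{proof}

\begin{prop}\label{tor}
For every Steenrod module $N$ over $R$ there is a natural isomorphism
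\[ \Tor^\A_*(\F,N)\cong\Tor^\A_*(\F,\DR(N)). \]
\end{prop}

\begin{proof}
Make $\omega$ a right $\B$-module through $\B\cong\D\otimes\A\to\D$. By Corollary \ref{iso}(2) and Lemma \ref{residue}, the positive-degree elements of $\A\subset\B$ annihilate $1\in\omega$. This gives a map of right $\B$-modules $\F\otimes_\A\B\to\omega$. Both sides are free over $R$ on $1$, so it is an isomorphism. As $\B$ is free over $\A$, we obtain
\[ \Tor^\A_*(\F,N)\cong\Tor^\B_*(\omega,N)\cong\Tor^{\D\otimes\A}_*(\omega\otimes\F,N). \]
Let $F_\bullet$ be a free resolution of the right $\A$-module $\F$. By Lemma \ref{flat}, $\omega\otimes F_\bullet$ is a flat resolution of $\omega\otimes\F$. So the last group is the homology of $F_\bullet\otimes_\A\DR(N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{algebra}(3)]
In this proof Ext refers to maps of degree zero; the other internal degrees are obtained by shifting the target. Let $K$ be a finite-dimensional $\A$-module, with dual $K^\vee$. For any $\A$-module $N$, the group $\Ext^s_\A(N,K)$ is dual to the degree zero part of $\Tor_s^\A(\F,K^\vee\otimes N)$. Applying Proposition \ref{tor} to $K^\vee\otimes N$ and using Corollary \ref{iso}(3) gives isomorphisms
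\begin{equation}\label{natural}
\Ext^s_\A(N,K)\cong\Ext^s_\A(\DR(N),K),
\end{equation}
natural in $K$. The module $\DR(N)$ is itself finite-dimensional. By the Yoneda lemma, the case $s=0$ is induced by an $\A$-linear map $\varphi:N\to\DR(N)$.

For $s>0$, every class in $\Ext^s_\A(\DR(N),K)$ dies in some finite-dimensional $K'\supset K$. To see this, embed $K$ in the injective module $\Hom_\F(\A,K)$, where the class becomes a coboundary. That module is bounded above and finite-dimensional in each degree, while a minimal free resolution of $\DR(N)$ is bounded below. So the bounding cochain has finite-dimensional image.

By the naturality of (\ref{natural}), every class in $\Ext^s_\A(N,K)$ also dies in some such $K'$. It is then the image of a class in $\Ext^{s-1}_\A(N,K'/K)$ under the connecting map. Since $\varphi^*$ commutes with connecting maps, induction on $s$ shows that
\[ \varphi^*:\Ext^s_\A(\DR(N),K)\ra\Ext^s_\A(N,K) \]
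is surjective for all $s$ and $K$. By (\ref{natural}) the two sides have the same finite dimension, so $\varphi^*$ is an isomorphism.
\end{proof}

\section{A non-convergence result}

The functor $\Sw$ takes finite disjoint unions to products, so its coassembly map is an equivalence on every finite set. By the recognition principle of \cite[\S2]{tower}, $P_n\Sw(X)\simeq F(X_+,A(*))$ for all $n\geq1$ and all finite complexes $X$. The same formula gives the finitary extension to $BG$. So Theorem \ref{swan}(2) says that this tower fails to converge at $BG$, even after completion. The only property of coassembly that we use is its naturality in $X$.

\begin{proof}[Proof of Theorem \ref{swan}]
The cofiber sequence in (1) is the localization sequence \cite{BGT} of the quotient $\St$, combined with Theorem \ref{cyclic}. Since $K_0(\Sph_p)=\Z$ and $K_0(\Sph[C_p])=K_0(\Z[C_p])$, it gives an exact sequence
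\[ K_0(\Z[C_p])\ra\pi_0\Sw(BC_p)\ra\Z[\Z_p/\Z]\ra0 . \]
Let $O=\Z[\zeta_p,1/p]$, a localization of $\Z[C_p]$. Sending $V$ to $\sum(-1)^i[H_i(V;\Z)\otimes_{\Z[C_p]}O]$ defines a homomorphism $\pi_0\Sw(BC_p)\to K_0(O)$. Its restriction to $K_0(\Z[C_p])$ is an isomorphism. This follows from Rim's theorem $K_0(\Z[C_p])\cong K_0(\Z[\zeta_p])$ \cite{Rim}, because the prime over $p$ is principal. So the first map in the sequence is split injective, which finishes (1).

For (2), choose a subgroup $C\subset G$ of order $p$. Choose the representatives $\lambda$ for $\Z_p/\Z$ to lie in $2\Z_p$, with $0$ among them. For each nonzero representative put
\[ z_\lambda=[\Ind_C^G\tw\lambda]-[\Ind_C^G\Sph]\in\pi_0\Sw(BG). \]

We first show that $\alpha(z_\lambda)=0$. If $n\geq0$ is even, then $S(nL)$ is a finite free $C$-complex whose orbit space has Euler characteristic zero. So $[\tw n]=[\Sph]$ in $\pi_0\Sw(BC)$. Let $X\subset BG$ be a finite subcomplex. Its preimage in the covering space $BC$ is finite, and there $\tw\lambda$ agrees with $\tw n$ for some even $n\geq0$. Hence $z_\lambda$ restricts to zero in $\pi_0\Sw(X)$, and by naturality $\alpha(z_\lambda)$ vanishes on $X$. The homotopy groups of $A(*)$ are finitely generated \cite{Dwy} and $BG$ is rationally trivial, so the Mittag-Leffler condition holds in the Milnor sequence for the skeleta of $BG$. Therefore $\alpha(z_\lambda)=0$.

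Restriction to $C$ gives a homomorphism
\[ \chi:\pi_0\Sw(BG)\ra K_0(\St)=\Z[\Z_p/\Z]. \]
By the double coset formula, the restriction of $\Ind_C^G\tw\lambda$ is a sum of free cells and $m=|W_GC|$ conjugates of $\tw\lambda$. Each conjugate has localized cohomology $Rx^\lambda$, so it has the same class as $\tw\lambda$ in $K_0(\St)$. Thus
\[ \chi(z_\lambda)=m\,([\lambda]-[0]). \]
So the $z_\lambda$ generate a free abelian group of rank $2^{\aleph_0}$, on which $\chi$ is injective.

No nonzero element of $\Z[\Z_p/\Z]$ is divisible by every power of $p$. Hence this group injects into $\pi_0$ of the $p$-completion. Finally, a virtual $G$-set $Z$ acts on $K_0(\St)$ as multiplication by $|Z^C|$, which is divisible by $p$ when $|Z|=0$. So $\chi$ carries the filtration by powers of the augmentation ideal into the $p$-adic filtration, and the group injects into that completion as well.
\end{proof}

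\end{document}
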